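# Cartan rigidity of acylindrically hyperbolic groups and W\*-superrigidity of mapping class group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every free ergodic probability measure preserving action of a countable acylindrically hyperbolic group, the group measure space factor has a unique Cartan subalgebra up to unitary conjugacy. Consequently, all such actions of non-exceptional mapping class groups, in any genus, are W\*-superrigid. This was conjectured by Chifan, Ioana and Kida. The same holds for $\mathrm{Out}(F_N)$, $N\ge3$. The proof uses no approximation property of the group.

## 1. Introduction

Groups are countable unless they are groups of unitaries, and tracial von Neumann algebras have separable predual.

A group $\Gamma$ is *Cartan-rigid* if, for every free ergodic probability measure preserving (pmp) action $\Gamma\curvearrowright X$, all Cartan subalgebras of $L^\infty(X)\rtimes\Gamma$ are unitarily conjugate. Such an action is *W\*-superrigid* if every free ergodic pmp action $\Lambda\curvearrowright Y$ with $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$ is *stably conjugate* to it. This means that the two actions are induced from actions of finite index subgroups which become conjugate after dividing by finite normal subgroups.

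### Previous results

Building on Ozawa–Popa [OP], Popa and Vaes proved that non-elementary hyperbolic groups and their products are Cartan-rigid [PV1, PV2]. Their proof uses weak amenability. Ioana deduced Cartan rigidity for many amalgamated free products [Io]. The first group all of whose free ergodic pmp actions are W\*-superrigid was found by Houdayer, Popa and Vaes [HPV].

Chifan, Ioana and Kida [CIK] proved W\*-superrigidity for all free ergodic pmp actions of the central quotients $\tilde B_n$ of braid groups, $n\ge4$. They also covered most mapping class groups of genus at most $2$, and finite index subgroups of products of these groups. They conjectured the same in every genus $g\ge3$ [CIK, §4.3]. In addition, they proved Cartan rigidity for relatively hyperbolic groups with finitely generated residually finite peripheral subgroups, and conjectured it for arbitrary peripheral subgroups.

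Later results give W\*-superrigidity for surface braid groups [CK], and Cartan rigidity for many two-dimensional Artin groups [HH] and for further relatively hyperbolic groups [CTY].

To my knowledge, the best results for general mapping class groups and acylindrically hyperbolic groups come from proper proximality [BIP]. Horbez, Huang and Lécureux established this property for mapping class groups [HHL]. Osin, Toyosawa and Yang recently established it for all acylindrically hyperbolic groups [OTY]. It gives uniqueness only among *weakly compact* Cartan subalgebras. For $\mathrm{Out}(F_N)$, Guirardel and Horbez proved measure equivalence rigidity and asked to what extent an action is determined by its von Neumann algebra [GH].

### New results

Let $S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures.

**Theorem A.** *Let $\Gamma$ be a finite index subgroup of either*

1. *$\mathrm{Mod}(S_{g_1,n_1})\times\dots\times\mathrm{Mod}(S_{g_k,n_k})$, where $3g_i+n_i-4>0$ for all $i$, or*
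2. *$\mathrm{Out}(F_N)$, where $N\ge3$.*

*Then every free ergodic pmp action of $\Gamma$ is W\*-superrigid. In case 1, if no $(g_i,n_i)$ equals $(1,2)$ or $(2,0)$ and every finite index subgroup of $\Gamma$ acts ergodically, then stable conjugacy can be replaced by conjugacy.*

Since $\tilde B_n$ has finite index in $\mathrm{Mod}(S_{0,n+1})$, the main theorem of [CIK] is contained in the genus zero case. Theorem A follows from known orbit equivalence rigidity theorems and the next result. Together they prove both conjectures mentioned above.

**Theorem B.** *Every acylindrically hyperbolic group is Cartan-rigid. More generally, let $G$ be an infinite group with a series $\{e\}=G_0\lhd G_1\lhd\dots\lhd G_n=G$ in which each $G_i/G_{i-1}$ is finite or acylindrically hyperbolic. Then $G$ is Cartan-rigid, and $L(G)$ has no Cartan subalgebra.*

The main work is the following theorem. The terminology is recalled in §3 and §4.

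**Theorem C.** *Let $\Gamma$ be acylindrically hyperbolic, and let $M=B\rtimes\Gamma$ be a tracial crossed product, possibly twisted by a 2-cocycle. Let $p\in M$ be a nonzero projection and $A\subset pMp$ a von Neumann subalgebra that is amenable relative to $B$. If $M\prec_M\mathcal N_{pMp}(A)''$, in particular if $A$ is regular in $pMp$, then $A\prec_MB$.*

### Method

Suppose that $A\not\prec_MB$. We adjoin to the algebraic crossed product the indicator function of a suitable half-space of $\Gamma$ (§2). We then consider the $A$-central states on the resulting C\*-algebra that restrict to the trace. The key point is that this weak\*-compact convex set is *norm separable*. This rests on an estimate for products of truncated elements (§3). A fixed point theorem then gives a state that is central for the normalizer, which is impossible (§4).

The use of central states on boundary crossed products follows [BC, BIP]. The estimate in §3 was suggested by the Cotlar identity for the free Hilbert transforms of Mei and Ricard [MR]. The scarcity of central states is akin to the duplicity phenomenon for representations of free groups [HKS].

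## 2. Cuts

For $E\subset\Gamma$ write $E^c=\Gamma\setminus E$. A family of sets has *multiplicity at most $m$* if every point lies in at most $m$ of its members, counted with their indices.

**Definition 2.1.** A *cut* of $\Gamma$ is a pair of disjoint sets $U,V\subset\Gamma$, with $e\in U$, satisfying the following conditions.

**(C1)** Each of $U^c$ and $V^c$ has an infinite sequence of pairwise disjoint left translates.

**(C2)** There are sets $S_0,S_1\subset\Gamma$ and an integer $m$ such that:

- if $sU\cap U\ne\emptyset$ and $sV\cap V\ne\emptyset$, then $s$ or $s^{-1}$ lies in $S_0\cup S_1$;
- if $s\in S_0$, then $sU\subset U$ and $s^{-1}V\subset V$;
- the families $(sU)_{s\in S_1}$ and $(s^{-1}V)_{s\in S_1}$ have multiplicity at most $m$.

**(C3)** For each $k\in\Gamma$, the function $1_{kU}$ is constant on $gU$ for all but finitely many $g\in V^{-1}$.

The model is the pair of half-trees determined by an edge of the Cayley tree of a non-abelian free group. In that case one can take $S_1=\emptyset$.

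**Proposition 2.2.** *Every acylindrically hyperbolic group has a cut.*

*Proof.* By Balasubramanya's theorem [Ba], $\Gamma$ has a Cayley graph, for a possibly infinite generating set, which is quasi-isometric to a tree and on which $\Gamma$ acts acylindrically and non-elementarily. Let $d$ be its metric. Acylindricity means that for every $D$ there are $L_D,n_D$ such that, whenever $d(x,y)\ge L_D$, at most $n_D$ group elements move both $x$ and $y$ by at most $D$.

Put $(x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$. There is $\delta\ge0$ such that, for all vertices $o,x,y,z$,
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta, \tag{2.1}$$
and every edge path from $x$ to $y$ contains a vertex within distance $(x|y)_o+\delta$ of $o$. The last assertion follows from the bottleneck property of quasi-trees [Ma]: a path from $x$ to $y$ passes uniformly close to every point of a geodesic $[x,y]$.

*Construction.* Choose independent loxodromic elements $t,h\in\Gamma$ [Os, Theorem 1.1]. Then $c=\sup_{i,j\in\mathbb Z}(t^i|h^j)_e$ is finite. Fix $r>c+2\delta$. Put
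$$a=t^N,\qquad b=e,\qquad L=d(a,b),$$
where $N$ will be large. Let $U$ be the set of $x\in\Gamma$ such that every path from $a$ to $x$ meets the closed ball $B(b,r)$. Define $V$ in the same way with $a$ and $b$ interchanged. Then $e\in U$, and
$$x\in U\ \Rightarrow\ (a|x)_b\le r,\qquad x\notin U\ \Rightarrow\ (a|x)_b>r-\delta. \tag{2.2}$$
If $(x|y)_b>r$, then a geodesic $[x,y]$ avoids $B(b,r)$. Hence
$$(x|y)_b>r\ \Rightarrow\ 1_U(x)=1_U(y). \tag{2.3}$$
The symmetric statements hold for $V$. Since $(a|x)_b+(b|x)_a=L$, the sets $U$ and $V$ are disjoint when $L>2r$.

*Proof of (C1).* If $x\notin U$, then $(a|x)_e>c+\delta$. So (2.1) gives $(x|h^j)_e\le c+\delta$ for all $j$. If both $x$ and $h^{-j}x$ lie in $U^c$, then
$$d(e,h^j)=(x|h^j)_e+(h^{-j}x|h^{-j})_e\le2(c+\delta).$$
Thus $U^c\cap h^jU^c=\emptyset$ for all large $|j|$, which proves (C1) for $U$. The same argument, with $t^{-N}$ in place of $t^N$, applies to $a^{-1}V$.

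*Aligned tuples.* Call $(x_0,\dots,x_n)$ *$D$-aligned* if $\sum_i d(x_{i-1},x_i)\le d(x_0,x_n)+D$. This property passes to subtuples, translates and reversals. We use two consequences of (2.1).

**(A1)** If $(x,y,z)$ and $(y,z,w)$ are $D$-aligned and $d(y,z)>D+\delta$, then $(x,y,z,w)$ is $(2D+2\delta)$-aligned.

Indeed, $(x|y)_z>D/2+\delta$ and $(y|w)_z\le D/2$, so $(x|w)_z\le D/2+\delta$.

**(A2)** If $(x,z,y)$ and $(x,z',y)$ are $D$-aligned, then $d(z,z')\le|d(x,z)-d(x,z')|+D+2\delta$.

Indeed, $(z|z')_x\ge\min\{d(x,z),d(x,z')\}-D/2-\delta$.

Acylindricity gives a third fact.

**(A3)** Suppose $L\ge L_{2D+2\delta}$, and let $R\ge0$. The number of $g\in\Gamma$ such that $(x,ga,gb,y)$ is $D$-aligned and $d(x,ga)\le R$ is bounded independently of $x,y$. The same holds with $a$ and $b$ interchanged.

Indeed, suppose two such elements $g,g'$ give the same value of the integer $d(x,ga)$. By (A2), $g^{-1}g'$ moves both $a$ and $b$ by at most $2D+2\delta$.

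From now on, $O(1)$ denotes a quantity bounded in terms of $r$ and $\delta$ only, and *aligned* means $O(1)$-aligned. Only finitely many such constants occur, and none depends on $N$. We choose $N$ last, so that $L$ is large compared with these constants and with the acylindricity thresholds they determine.

By (2.2), the triples $(v,a,b)$ and $(a,b,u)$ are $2r$-aligned for $v\in V$ and $u\in U$. By (A1),
$$(v,a,b,u)\text{ is aligned for all }v\in V,\ u\in U. \tag{2.4}$$

*Proof of (C3).* Let $g\in V^{-1}$, and suppose that $1_{kU}$ is not constant on $gU$. Choose $u\in U$ with $1_{kU}(gu)\ne1_{kU}(gb)$. By (2.3), $(gb,kb,gu)$ is $2r$-aligned. By (2.4), $(e,ga,gb,gu)$ is aligned. Hence $(e,ga,gb,kb,gu)$ is aligned, and so is $(e,ga,gb,kb)$. In particular $d(e,ga)\le d(e,kb)+O(1)$. By (A3), there are only finitely many such $g$.

*Proof of (C2).* Let $S$ be the set of $s$ for which there are $x\in V\cap sV$ and $y\in U\cap sU$ with $d(x,a)\le d(x,sa)$. If both intersections are nonempty, then $s\in S$ or $s^{-1}\in S$, as one sees by translating by $s^{-1}$. Put
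$$S_0=\{s\in S:d(a,sa)>2L\},\qquad S_1=S\setminus S_0.$$

Take $s\in S$ with $x,y$ as above, and put $\ell=d(x,sa)-d(x,a)\ge0$. Both $(x,a,b,y)$ and $(x,sa,sb,y)$ are aligned. By (A2), the mutual distances of $a,b,sa,sb$ agree up to $O(1)$ with those of the real numbers $0,L,\ell,\ell+L$. In particular, $(a,sa,sb)$ and $(a,b,sb)$ are aligned, and $d(b,sb)=d(a,sa)+O(1)$.

Suppose $s\in S_0$. Then $(a,b,sa,sb)$ is aligned. For $u\in U$ and $v\in V$, (A1) shows that $(b,sa,sb,su)$ and $(v,a,b,sa)$ are aligned. Consequently
$$(sb|su)_b\ge2L-O(1)>r,\qquad (v|a)_{sa}\ge2L-O(1)>r.$$
By (2.3) and its analogue for $V$, the function $1_U$ is constant on $sU$, and $1_{sV}$ is constant on $V$. Since $sU$ meets $U$ and $sV$ meets $V$, we get $sU\subset U$ and $V\subset sV$.

Suppose $s\in S_1$. If $z\in sU$, then $(a,sa,sb,z)$ is aligned by (A1), and $d(a,sa)\le2L$. If $z\in s^{-1}V$, then $(sz,a,b,sb)$ is aligned by (A1). Hence $(b,s^{-1}b,s^{-1}a,z)$ is aligned, and $d(b,s^{-1}b)\le2L+O(1)$. In both cases, (A3) bounds the number of possible $s$ independently of $z$. ∎

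## 3. Two estimates for truncations

In this section and the next, $\Gamma$ is any group with a cut $(U,V)$.

The notation $M=B\rtimes\Gamma$ means that $(M,\tau)$ is generated by a unital von Neumann subalgebra $B$ and unitaries $(u_g)_{g\in\Gamma}$ normalizing $B$, with
$$u_e=1,\qquad u_gu_h\in Bu_{gh},\qquad E_B(u_g)=0\quad(g\ne e).$$
Let $M_0$ be the linear span of the spaces $Bu_g$. It is a weakly dense $*$-subalgebra of $M$. We write $x\in M_0$ as a finite sum $x=\sum_gx_g$ with $x_g\in Bu_g$.

For $E\subset\Gamma$, let $P_E\in\langle M,e_B\rangle$ be the projection of $L^2(M)$ onto the closed span of the $Bu_g$ with $g\in E$. It commutes with $B$, and $u_gP_Eu_g^*=P_{gE}$.

Let $\mathcal B$ be the countable Boolean algebra generated by the left translates of $U$, and put
$$\mathcal D_0=\operatorname{span}\{xP_E:x\in M_0,\ E\in\mathcal B\}.$$
This is a unital $*$-subalgebra of $\langle M,e_B\rangle$. Let $\mathcal D$ be its norm closure.

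We write $T[x]$ for the image of the *vector* $x\in M\subset L^2(M)$ under an operator $T$, to distinguish it from the product $Tx$. If $x\in M_0$, then $T[x]\in M_0$ for $T\in\mathcal D_0$, and $P_E[x]\in M_0$ for every $E\subset\Gamma$.

Let $\mathcal H$ carry a unital representation of $\mathcal D$. Call $\zeta\in\mathcal H$ *subtracial* if $\|x\zeta\|\le\|x\|_2$ for all $x\in M_0$. Fix such a vector and put $\eta=P_U\zeta$. Then $\|\eta\|\le1$. Since $P_U$ commutes with $B$,
$$c\eta\in P_{gU}\mathcal H\quad\text{and}\quad\|c\eta\|\le\|c\|_2\qquad(c\in Bu_g). \tag{3.1}$$

In general $\eta$ is not subtracial, and the truncation $x\mapsto P_{V^{-1}}[x]$ is not bounded in operator norm. Nevertheless the following holds.

**Lemma 3.1.** *If $x\in M_0$, $\|x\|\le1$ and $w=P_{V^{-1}}[x]$, then $\|w\eta\|^2\le2(1+m)$.*

*Proof.* Put $h=w^*w$. Then
$$\|w\eta\|^2=\sum_s\langle h_s\eta,\eta\rangle,\qquad h_s=\sum_{g\in V^{-1},\ gs\in V^{-1}}x_g^*x_{gs}. \tag{3.2}$$
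The term $\langle h_s\eta,\eta\rangle$ vanishes unless $sV\cap V\neq\emptyset$ and $sU\cap U\ne\emptyset$. The terms for $s$ and $s^{-1}$ are complex conjugates. By (C2), it therefore suffices to bound $|\sum_{s\in E}\langle h_s\eta,\eta\rangle|$ by $1$ for finite $E\subset S_0$, and by $m$ for finite $E\subset S_1$.

Let $E\subset S_0$. For $s\in E$ we have $V^{-1}s\subset V^{-1}$, so (3.2) gives $h_s=(w^*x)_s$. Hence $f=\sum_{s\in E}h_s$ satisfies
$$\|f\|_2\le\|w^*x\|_2\le\|w\|_2\le1.$$
Since $sU\subset U$ for $s\in E$, we have $f\eta\in P_U\mathcal H$. Thus
$$|\langle f\eta,\eta\rangle|=|\langle f\eta,\zeta\rangle|=|\langle\eta,f^*\zeta\rangle|\le\|f\|_2\le1.$$

Let $E\subset S_1$. By (3.2), $h_s$ is the $s$-component of $x^*\,P_{V^{-1}\cap V^{-1}s}[x]$. Hence $\|h_s\|_2\le\|P_{V^{-1}s}[x]\|_2$. The sets $V^{-1}s=(s^{-1}V)^{-1}$, $s\in E$, have multiplicity at most $m$, so $\sum_{s\in E}\|h_s\|_2^2\le m$. Also $\sum_{s\in E}P_{sU}\le m$. By (3.1) and Cauchy–Schwarz,
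$$\Big|\sum_{s\in E}\langle h_s\eta,\eta\rangle\Big|\le\sum_{s\in E}\|h_s\|_2\,\|P_{sU}\eta\|\le m.\qquad∎$$

**Lemma 3.2.** *Let $w_n\in M_0$ be supported on $V^{-1}$, and suppose that $\|(w_n)_g\|_2\to0$ for each $g\in\Gamma$. Then for every $T\in\mathcal D_0$,*
$$\|T(w_n\eta)-T[w_n]\,\eta\|\to0.$$

*Proof.* It suffices to treat $T=P_E$ with $E\in\mathcal B$. By (C3), there is a finite set $F$ such that $1_E$ is constant on $gU$ for all $g\in V^{-1}\setminus F$. Since $e\in U$, this constant is $1_E(g)$. By (3.1),
$$\|P_E(w_n\eta)-P_E[w_n]\eta\|=\Big\|\sum_{g\in F}(P_E-1_E(g))(w_n)_g\,\eta\Big\|\le\sum_{g\in F}\|(w_n)_g\|_2\to0.\qquad∎$$

## 4. Proof of Theorem C

By Proposition 2.2, we may use the setting of §3.

Recall Popa's theorem [Po2, Theorem 2.1 and Corollary 2.3]. For possibly non-unital von Neumann subalgebras $N_1,N_2\subset M$, the following are equivalent, and are denoted $N_1\prec_MN_2$:

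- $1_{N_1}L^2(M)1_{N_2}$ contains a nonzero $N_1$-$N_2$-subbimodule that is finitely generated as a right $N_2$-module;
- there is no sequence $z_n\in\mathcal U(N_1)$ with $\|E_{N_2}(x^*z_ny)\|_2\to0$ for all $x,y\in1_{N_1}M1_{N_2}$.

Let $\widetilde K$ be the set of positive functionals $\varphi$ on $\langle M,e_B\rangle$ such that
$$\varphi(x)=\tau(xp)\quad(x\in M),\qquad \varphi(a^*Ta)=\varphi(T)\quad(a\in\mathcal U(A),\ T\in\langle M,e_B\rangle).$$
Amenability of $A$ relative to $B$ means that $\widetilde K\ne\emptyset$ [OP, §2.2]. Put $\mathcal G=\mathcal N_{pMp}(A)$ and $Q=\mathcal G''\subset pMp$. We write $(Q)_1$ and $(M)_1$ for the unit balls.

### 4.1. Using the size of the normalizer

Since $M\prec_MQ$, there is a nonzero $M$-$Q$-subbimodule of $L^2(M)p$ that is finitely generated over $Q$. It has the form $L^2(M)p'$ for a projection $p'\in Q'\cap pMp$. Replace $p,A,\mathcal G,Q$ by $p',Ap',\mathcal Gp',Qp'$. Relative amenability is preserved, and $Ap'\prec_MB$ implies $A\prec_MB$. We will only use that $\mathcal G$ is a group of unitaries of $pMp$ that normalizes $A$ and generates $Q$.

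We may thus assume that $L^2(M)p$ is finitely generated over $Q$. Then there are $\beta_1,\dots,\beta_l\in L^2(M)p$ with
$$(M)_1\,p\subset\beta_1(Q)_1+\dots+\beta_l(Q)_1. \tag{4.1}$$
To see this, choose right $Q$-modular partial isometries $L_j:L^2(Q)\to L^2(M)p$ with $\sum_{j=1}^lL_jL_j^*=1$, and put $\beta_j=L_j(p)$. For $x\in(M)_1$, the map $y\mapsto L_j^*(xy)$ is a right $Q$-modular contraction of $L^2(Q)$. It is therefore left multiplication by some $y_j\in(Q)_1$, and $xp=\sum_j\beta_jy_j$.

The next lemma will be used twice.

**Lemma 4.1.** *Let $\mathcal H$ carry a unital representation of $\mathcal D$, and let $W:L^2(M)p\to\mathcal H$ be a left $M_0$-modular contraction. Suppose that $\mu$ is a finite, finitely additive positive measure on the subsets of $\Gamma$ such that*
$$\|P_{kU}W(y)\|^2\le\mu(kV^c)\qquad(k\in\Gamma,\ y\in\mathcal U(Q)). \tag{4.2}$$
*Then $W(p)=0$.*

*Proof.* By the Russo–Dye theorem, (4.2) holds for all $y\in(Q)_1$. By (C1), choose $t_i\in\Gamma$ with the sets $t_iV^c$ pairwise disjoint. For $b\in B$ and $s\in\Gamma$,
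$$\sup_{y\in(Q)_1}\|P_{t_iU}W(bu_sy)\|\le\|b\|\,\mu(s^{-1}t_iV^c)^{1/2}\longrightarrow0\qquad(i\to\infty).$$
By linearity and $L^2$-approximation, $\sup_{y\in(Q)_1}\|P_{t_iU}W(\beta y)\|\to0$ for every $\beta\in L^2(M)$. By (4.1),
$$\sup_{g\in\Gamma}\|P_{t_iU}W(u_gp)\|\longrightarrow0.$$
For every $i$, this supremum equals $\sup_{k\in\Gamma}\|P_{kU}W(p)\|$. The latter equals $\|W(p)\|$, because $U^c$ has infinitely many disjoint translates. ∎

### 4.2. The central functionals form a separable set

Let $K\subset\mathcal D^*$ be the set of restrictions to $\mathcal D$ of elements of $\widetilde K$. It is nonempty, convex and weak\*-compact.

**Proposition 4.2.** *If $A\not\prec_MB$, then $K$ is norm separable.*

*Proof.* **Step 1: a reference representation.** By Popa's theorem, there are $z_n\in\mathcal U(A)$ with $\|P_{\{g\}}[z_n]\|_2\to0$ for every $g\in\Gamma$. By Kaplansky's density theorem, choose $x_n\in M_0$ with $\|x_n\|\le1$ and $\|x_n-z_n\|_2\to0$.

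Fix a free ultrafilter $\omega$ on $\mathbb N$. For $k\in\Gamma$, $T\in\mathcal D$ and $E\subset\Gamma$, define
$$w_{n,k}=P_{V^{-1}}[x_nu_k],\qquad \nu_k(T)=\lim_{n\to\omega}\langle T[w_{n,k}],w_{n,k}\rangle,\qquad \mu(E)=\lim_{n\to\omega}\|P_{E^{-1}}[x_n]\|_2^2.$$
Each $\nu_k$ is a positive functional on $\mathcal D$, and $\mu$ is a finite, finitely additive measure. Since $gk\notin V^{-1}$ if and only if $g^{-1}\in kV^c$, we have
$$\lim_{n\to\omega}\|x_nu_k-w_{n,k}\|_2^2=\mu(kV^c). \tag{4.3}$$

For $b\in B$, we have $\|bw_{n,k}\|_2\le\|bx_nu_k\|_2\le\|b\|_2$, and so $\nu_k(b^*b)\le\|b\|_2^2$. The algebra $\mathcal D_0$ is spanned by the elements $u_gP_Eb$, where $(g,E)$ ranges over the countable set $\Gamma\times\mathcal B$ and $b\in B$. Since $L^2(B)$ is separable, the GNS space of $\nu_k$ is separable.

Let $\sigma$ be the direct sum of these GNS representations, for $k\in\Gamma$. Let $q\in\mathcal D^{**}$ be the central projection such that $q\mathcal D^{**}$ is the kernel of the normal extension of $\sigma$. Then $\nu_k(q)=0$ for all $k$, and $(1-q)\mathcal D^{**}\cong\sigma(\mathcal D)''$ has separable predual. It therefore suffices to show that every element of $K$ vanishes on $q$.

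**Step 2: uniform approximation of $q$.** Fix $\varphi\in\widetilde K$. Let $(\mathcal H,\xi)$ be its GNS representation of $\langle M,e_B\rangle$. The restriction of this representation to $\mathcal D$ extends normally to $\mathcal D^{**}$. We must show that $q\xi=0$.

We have $p\xi=\xi$ and $\|x\xi\|=\|xp\|_2$ for $x\in M$. Since $q$ commutes with $M_0\subset\mathcal D$, the formula
$$W(x)=q(x\xi)\qquad(x\in Mp)$$
defines a left $M_0$-modular contraction $W:L^2(M)p\to\mathcal H$. The vector $W(x)$ is subtracial whenever $\|x\|\le1$.

By Kaplansky's theorem, there is a net of self-adjoint contractions $T_i\in\mathcal D_0$ converging $\sigma$-strongly to $q$ in $\mathcal D^{**}$. Then
$$\nu_k(T_i^2)\to0\qquad(k\in\Gamma). \tag{4.4}$$
We claim that also
$$\sup_{a\in\mathcal U(A)}\|(1-T_i)W(ay)\|\to0\qquad(y\in Q). \tag{4.5}$$

Let $v\in\mathcal G$ and $a\in\mathcal U(A)$. Since $av=v(v^*av)$ and $v^*av\in\mathcal U(A)$, the vectors $av\xi$ and $v\xi$ define the same functional on $\mathcal D$, and hence on $\mathcal D^{**}$. Thus
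$$\|(1-T_i)W(av)\|=\|(1-T_i)q(v\xi)\|.$$
The right side is independent of $a$ and tends to $0$. So (4.5) holds on the linear span of $\mathcal G$. This span is $\|\cdot\|_2$-dense in $Q$, and $\|(1-T_i)W(ay)\|\le2\|y\|_2$. This proves (4.5).

**Step 3: $W$ satisfies (4.2).** Fix $k\in\Gamma$ and $y\in\mathcal U(Q)$. Put
$$w_n=w_{n,k},\qquad\zeta=W(u_k^*y),\qquad\eta=P_U\zeta,\qquad\zeta_n=W(z_ny).$$
Then $\|\eta\|=\|P_{kU}W(y)\|\le1$. The vectors $\zeta$ and $\zeta_n$ are subtracial. In particular,
$$|\langle x\eta,\zeta_n\rangle|=|\langle\eta,x^*\zeta_n\rangle|\le\|\eta\|\,\|x\|_2\qquad(x\in M_0). \tag{4.6}$$

By Lemma 3.1, applied to $x_nu_k$, we have $\|w_n\eta\|\le C:=\sqrt{2(1+m)}$ for all $n$. For each fixed $i$, Lemma 3.2 and (4.6) give
$$\lim_{n\to\omega}|\langle T_i(w_n\eta),\zeta_n\rangle|\le\lim_{n\to\omega}\|T_i[w_n]\|_2=\nu_k(T_i^2)^{1/2}.$$
Writing $1=T_i+(1-T_i)$, we obtain
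$$\lim_{n\to\omega}|\langle w_n\eta,\zeta_n\rangle|\le\nu_k(T_i^2)^{1/2}+C\sup_n\|(1-T_i)\zeta_n\|.$$
By (4.4) and (4.5), the right side tends to $0$ along the net. Hence
$$\lim_{n\to\omega}\langle w_n\eta,\zeta_n\rangle=0. \tag{4.7}$$

On the other hand, $\|x_n^*z_ny-y\|_2\le\|x_n-z_n\|_2\to0$, so
$$\langle x_nu_k\eta,\zeta_n\rangle=\langle\eta,W(u_k^*x_n^*z_ny)\rangle\longrightarrow\langle\eta,\zeta\rangle=\|\eta\|^2.$$
Subtracting (4.7), and then using (4.6) and (4.3), we get
$$\|\eta\|^2=\lim_{n\to\omega}\langle(x_nu_k-w_n)\eta,\zeta_n\rangle\le\|\eta\|\,\mu(kV^c)^{1/2}.$$
This proves (4.2). By Lemma 4.1, $q\xi=W(p)=0$. ∎

### 4.3. A fixed point

The following variant of the Ryll-Nardzewski theorem is classical; compare [NP]. We include the short proof.

**Lemma 4.3.** *Let $K$ be a nonempty, convex, weak\*-compact, norm separable subset of a dual Banach space. Any group, countable or not, that acts on $K$ by weak\*-continuous affine norm isometries has a fixed point.*

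*Proof.* Let $Z\subset K$ be a minimal nonempty weak\*-closed invariant set, and let $\varepsilon>0$. Countably many closed norm balls of radius $\varepsilon$ cover $Z$, and these balls are weak\*-closed. By Baire's theorem, $Z$ has a nonempty relatively weak\*-open subset of norm diameter at most $2\varepsilon$. By minimality and compactness, finitely many translates of this subset cover $Z$.

Hence $Z$ is norm compact, and so is its norm closed convex hull. The group acts equicontinuously on this hull, so Kakutani's theorem [Ru, Theorem 5.11] gives a fixed point. ∎

*End of the proof of Theorem C.* Suppose that $A\not\prec_MB$. The group $\mathcal G$ acts on $\widetilde K$ by $\varphi_v(T)=\varphi(v^*Tv)$. For $\varphi\in\widetilde K$, Cauchy–Schwarz gives
$$|\varphi(x^*Ty)|\le\|T\|\,\|x\|_2\|y\|_2\qquad(x,y\in M,\ T\in\langle M,e_B\rangle). \tag{4.8}$$
Approximating $x$ and $y$ by elements of $M_0$ using Kaplansky's theorem, we deduce that
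$$|(\varphi-\psi)(x^*Ty)|\le\|(\varphi-\psi)|_{\mathcal D}\|\,\|x\|\,\|T\|\,\|y\| \tag{4.9}$$
for all $\varphi,\psi\in\widetilde K$, $x,y\in M$ and $T\in\mathcal D$.

By (4.9), the action descends to an action on $K$ by affine norm isometries. These maps are weak\*-continuous, because restriction $\widetilde K\to K$ is a quotient map of compact Hausdorff spaces.

By Proposition 4.2 and Lemma 4.3, there is $\varphi\in\widetilde K$ such that $\varphi_v=\varphi$ on $\mathcal D$ for every $v\in\mathcal G$. By (4.9), this equality holds on $\mathcal E=\operatorname{span}M\mathcal DM$. Since $\varphi(1-p)=0$, it follows that
$$\varphi(Tv)=\varphi_v(vT)=\varphi(vT)\qquad(T\in\mathcal E,\ v\in\mathcal G).$$
By linearity and (4.8), $\varphi(Ty)=\varphi(yT)$ for all $T\in\mathcal E$ and $y\in Q$.

Let $\xi$ be the GNS vector of $\varphi$. Put $W(x)=x\xi$ for $x\in Mp$, and $\mu(E)=\varphi(P_E)$. For $k\in\Gamma$ and $y\in\mathcal U(Q)$, the inclusion $U\subset V^c$ gives
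$$\|P_{kU}W(y)\|^2=\varphi(y^*P_{kU}y)=\mu(kU)\le\mu(kV^c).$$
Lemma 4.1 now gives $\tau(p)=\|W(p)\|^2=0$, a contradiction. ∎

## 5. Proofs of Theorems B and A

### Proof of Theorem B

Let $G\curvearrowright(B,\tau)$ be a trace preserving action, let $M=B\rtimes G$, and let $A\subset M$ be a Cartan subalgebra. We claim that $A\prec_MB$.

An abelian algebra is amenable relative to any unital subalgebra. So if $G$ is acylindrically hyperbolic, the claim is a special case of Theorem C.

For general $G$ we follow the induction scheme of [CIK]. Put $N_i=B\rtimes G_i$. It suffices to show that $A\prec_MN_i$ implies $A\prec_MN_{i-1}$. If $G_i/G_{i-1}$ is finite, this follows from the second criterion in Popa's theorem, since $E_{N_i}(x)=\sum_tE_{N_{i-1}}(xu_t^*)u_t$, where $t$ runs over a finite set of coset representatives.

Suppose that $G_i/G_{i-1}$ is acylindrically hyperbolic. Then $N:=N_i$ has the form $N_{i-1}\rtimes(G_i/G_{i-1})$ in the sense of §3. Since $A$ is a Cartan subalgebra and $A\prec_MN$, [CIK, Proposition 3.6] provides:

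- a nonzero projection $f\in N$ and a maximal abelian subalgebra $A_0\subset fNf$ such that $Q_0=\mathcal N_{fNf}(A_0)''$ has finite Pimsner–Popa index in $fNf$;
- nonzero projections $p_0\in A$ and $f'\in A_0'\cap fMf$, and a unitary $u\in M$, with $uAp_0u^*=A_0f'$.

We have $E_N(f')\in A_0'\cap fNf=A_0$. Choose $\varepsilon>0$ such that $r=1_{[\varepsilon,1]}(E_N(f'))\in A_0$ is nonzero. By [Po2, Lemma 3.5], the normalizer of $A_0r$ in $rNr$ generates $rQ_0r$, which has finite index in $rNr$. Finite index implies $N\prec_NrQ_0r$ [CIK, Lemma 2.4]. By Theorem C, $A_0r\prec_NN_{i-1}$.

Let $\mathcal K\subset rL^2(N)$ be a nonzero $A_0r$-$N_{i-1}$-subbimodule that is finitely generated on the right. For $\xi\in\mathcal K$,
$$\|f'\xi\|^2=\langle E_N(f')\xi,\xi\rangle\ge\varepsilon\|\xi\|^2.$$
So $f'\mathcal K\subset f'L^2(M)$ is a nonzero $A_0f'$-$N_{i-1}$-subbimodule that is finitely generated on the right. Hence $Ap_0\prec_MN_{i-1}$, and so $A\prec_MN_{i-1}$. This proves the claim.

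Take $B=L^\infty(X)$ for a free ergodic pmp action of $G$. Two Cartan subalgebras $A,B$ of a II$_1$ factor $M$ with $A\prec_MB$ are unitarily conjugate [Po1, Theorem A.1]. Thus $G$ is Cartan-rigid.

Finally, take $B=\mathbb C$. A Cartan subalgebra $A\subset L(G)$ would satisfy $A\prec\mathbb C$, so it would have a minimal projection. Since $A$ is maximal abelian, this projection would be minimal in $L(G)$. That is impossible because $G$ is infinite. ∎

### Proof of Theorem A

The groups $\mathrm{Mod}(S_{g,n})$ with $3g+n-4>0$ and $\mathrm{Out}(F_N)$ with $N\ge3$ are acylindrically hyperbolic. This is due to Masur–Minsky and Bowditch, and to Bestvina–Feighn, respectively; see [Os, §8]. The property passes to finite index subgroups.

If $\Gamma$ has finite index in a product $\Gamma_1\times\dots\times\Gamma_k$ of such groups, the subgroups $\Gamma\cap(\Gamma_1\times\dots\times\Gamma_i)$ form a normal series whose $i$-th quotient is a finite index subgroup of $\Gamma_i$. So in both cases of Theorem A, $\Gamma$ is Cartan-rigid by Theorem B.

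Suppose $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$. After a unitary conjugation, the isomorphism carries $L^\infty(X)$ onto $L^\infty(Y)$. The actions are therefore orbit equivalent [Si].

In case 1, Kida's theorem [Ki1] (see also [CIK, Theorem 2.14]) states that any free ergodic pmp action orbit equivalent to $\Gamma\curvearrowright X$ is stably conjugate to it. It also gives conjugacy under the additional hypotheses in Theorem A.

In case 2, let $\Sigma$ be the ergodic measure equivalence coupling associated with the orbit equivalence, so that $\Sigma/\Lambda\cong X$ and $\Sigma/\Gamma\cong Y$. We use the coupling rigidity of $\mathrm{Out}(F_N)$ proved in [GH], together with Furman's construction (see [Ki2, Theorem 3.5]). They give a homomorphism $\rho:\Lambda\to\mathrm{Out}(F_N)$ with finite kernel and finite index image, and a measurable map $\Phi:\Sigma\to\mathrm{Out}(F_N)$, such that almost everywhere
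$$\Phi((\gamma,\lambda)z)=\gamma\,\Phi(z)\,\rho(\lambda)^{-1}.$$

After translating $\Phi$ and conjugating $\rho$, we may assume that $\Sigma_0=\Phi^{-1}(e)$ has positive measure. Put $\Lambda_0=\rho^{-1}(\Gamma)$. By ergodicity, $\Sigma$ is induced from the action of $\{(\rho(\lambda),\lambda):\lambda\in\Lambda_0\}$ on $\Sigma_0$. Hence $\Lambda\curvearrowright Y$ is induced from $\Lambda_0\curvearrowright\Sigma_0$, and $\Gamma\curvearrowright X$ is induced from $\rho(\Lambda_0)\curvearrowright\Sigma_0/\ker\rho$. This is a stable conjugacy. ∎

**Remark.** Infinite normal subgroups of acylindrically hyperbolic groups are acylindrically hyperbolic [Os, Corollary 1.5]. So Theorem B also upgrades the orbit equivalence superrigidity theorems of [CK] for Torelli groups and Johnson kernels to W\*-superrigidity, for all the surfaces treated there. In [CK] this upgrade was obtained in genus one.
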